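\documentclass[11pt,reqno]{amsart}
\usepackage{hyperref}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\w}[1]{\langle {#1} \rangle}
\newcommand{\pf}{\noindent {\bf Proof. \hspace{2mm}}}
\newcommand{\ef}{\hfill $\Box$ \vskip 3mm}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\f}{\frac}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\vN}{{\mathcal N}}
\newcommand{\vC}{{\mathcal C}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

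\title[The Kramers-Fokker-Planck equation at positive density]{The many-body Kramers-Fokker-Planck equation with a decaying pair potential at positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{82C40, 82C22, 35Q84, 60K35}
\keywords{Kramers-Fokker-Planck equation, nonequilibrium statistical mechanics, large-time behavior of solutions, Gibbs measures, thermodynamic limit, hypocoercivity}

\begin{abstract}
We study the Kramers-Fokker-Planck equation for a gas at positive density, in any dimension $n\ge1$, with a smooth, repulsive and rapidly decaying pair potential. We determine the large-time behavior of its solutions uniformly in the volume, under an explicit condition which holds for every such potential at small activity, and for some of them at every activity. A local perturbation of the Gibbs state is asymptotic in $L^2$ to the density fluctuation field tested against a heat kernel, and the exponent in the remainder is optimal up to an arbitrarily small loss. It follows that the time correlations of local observables are given to leading order by $(4\pi Dt)^{-\f n2}$ times a form of rank one, where $D$ is the derivative of the pressure with respect to the density. This is the many-body counterpart of the expansion known for one particle in a decaying potential.
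\end{abstract}

\maketitle

\section{Introduction}

This work is concerned with the return to equilibrium of a gas governed by the Langevin equations
\be\label{sde}
dx_j=v_j\,dt,\qquad dv_j=-\na_{x_j}H\,dt-v_j\,dt+\sqrt2\,dB_j,\qquad H=\sum_{i<j}V(x_i-x_j).
\ee
The particles move in the torus $\bT=\bR^n/\Lambda\bZ^n$, and their number $N$ is of the order of the volume $\Lambda^n$. The equilibrium state at activity $z>0$ is the Gibbs measure
\[
\mu=\f1{\mathcal Z}\sum_{N\ge0}\f{z^N}{N!}\,e^{-H}\prod_{j=1}^Ndx_j\,\gamma(dv_j),
\]
where $\gamma$ is the standard Gaussian measure on $\bR^n$. The density of the law of the gas with respect to $\mu$ solves the Kramers-Fokker-Planck (KFP) equation $\partial_tf+Pf=0$, with
\be\label{P}
P=\sum_j\big(-\Delta_{v_j}+v_j\cdot\na_{v_j}\big)+T,\qquad T=\sum_j\big(v_j\cdot\na_{x_j}-\na_{x_j}H\cdot\na_{v_j}\big).
\ee
We suppose that $V\in\mathcal S(\bR^n)$ is even and nonnegative, and that
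\be\label{ass}
\inf_{\xi\in\bR^n}\Big(1+z\int_{\bR^n}e^{-ix\cdot\xi}\,(1-e^{-V(x)})\,dx\Big)>0 .
\ee
On $\bT$, $V$ stands for the periodized potential. Condition (\ref{ass}) holds if $z\int(1-e^{-V})<1$. Since $|1-e^{-V}-V|\le V^2/2$, it also holds if $\widehat V\ge0$ and $z\int V^2<2$. It holds for all $z$ if $1-e^{-V}$ is positive definite, as for $V=-\ln(1-\f12e^{-|x|^2})$.

For a single particle in a decaying potential, the large-time behavior was found by Wang \cite{w} for $n=3$, by Novak and Wang \cite{nw} for $n=1$, and by Pan, Wang and Zhu \cite{pwz} for $n\ge4$. If the potential decays fast enough, the semigroup is equal in weighted $L^2$-spaces to
\be\label{one}
(4\pi t)^{-\f n2}\w{\cdot,\mathfrak M}\mathfrak M+O(t^{-\f n2-\ep}),
\ee
where $\mathfrak M$ is the Maxwell-Boltzmann distribution. The physical picture behind these works is that of a gas with noise and short-range forces, and it is natural to ask what becomes of (\ref{one}) when the particles interact with each other at positive density. The threshold spectral analysis used there is then not available, because the interaction is no longer a localized perturbation of the free operator. Nor does hypocoercivity \cite{v} give the answer: the Hessian of $H$ is not bounded uniformly in $N$, and the spectral gap closes as $\Lambda\to\infty$.

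For the system (\ref{sde}), Olla and Varadhan \cite{ov} proved a hydrodynamic limit, and Olla and Tremoulet \cite{ot} identified the equilibrium density fluctuations, as Spohn \cite{sp} had done for Brownian particles. These are scaling limits for macroscopic fields, and they do not give the decay of a local observable. That question has been studied for reversible conservative dynamics. The exact asymptotics of the variance was obtained by Janvresse, Landim, Quastel and Yau \cite{jlqy} for zero-range processes, and recently by Gu and Yang \cite{gy} for speed-change exclusion processes. In both cases the invariant measure is a product. For mixing Gibbs measures on the lattice, Cancrini, Cesi and Roberto \cite{ccr} proved the upper bound $t^{-\f n2+\ep}$. In the continuum, Gu \cite{gu} obtained $t^{-\f n2}$ up to a logarithm for uniformly elliptic dynamics which leave the Poisson measure invariant. The dynamics (\ref{sde}) is neither reversible nor elliptic, and its invariant measure is not a product. We know of no earlier result on its rate of relaxation which is uniform in the volume.

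Let $S(t)=e^{-tP}$. We denote by $\bE$, $\Var$ and $\Cov$ the expectation, variance and covariance for $\mu$, by $\|\cdot\|_q$ the norm of $L^q(\mu)$, and we write $\|\cdot\|=\|\cdot\|_2$. Set
\[
\rho=\Lambda^{-n}\,\bE N,\qquad \chi=\Lambda^{-n}\Var N,\qquad D=\rho/\chi,\qquad m(F)=\Cov(F,N).
\]
Thus $D$ is the derivative of the pressure with respect to the density $\rho$, and $m(F)/\chi$ is the derivative of $\bE F$ with respect to $\rho$. We shall see that $\rho$ and $\chi$ are bounded above and below uniformly in $\Lambda$. The density fluctuation field is
\[
Y(\phi)=\sum_j\phi(x_j)-\rho\int_\bT\phi\,dx .
\]
Let $p_t$ be the kernel of $e^{tD\Delta}$ on $\bT$, and let $|x|$ be the distance from $x$ to $0$ in $\bT$. Put $B_R=\{x\in\bT;\ |x|_\infty<R\}$. The translation $\tau_y$ replaces each $x_j$ by $x_j-y$ in a function of the configuration.

Our main result is the following.

\begin{theorem}\label{main}
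Let $n\ge1$, assume (\ref{ass}), and put $\kappa=\min(\f n4,\f12)$. For any $p>2$, $R_0>0$ and $\ep>0$ there exist $C$ and $t_0$ such that the following holds whenever $t_0\le t\le\Lambda$. Let $F,G$ depend only on the positions and velocities of the particles in $B_{R_0}$, with $\|F\|_p,\|G\|_p\le1$.

(a). One has
\be\label{maina}
\Big\|S(t)F-\bE F-\f{m(F)}\chi\,Y(p_t)\Big\|\le C\,t^{-\f n4-\kappa+\ep}.
\ee

(b). One has
\be\label{mainv}
\Big|\Var\big(S(t)F\big)-\f{m(F)^2}{\chi\,(8\pi Dt)^{\f n2}}\Big|\le C\,t^{-\f n2-\kappa+\ep},
\ee
and, for all $x\in\bT$,
\be\label{mainb}
\Big|\Cov\big(S(t)F,\tau_xG\big)-\f{m(F)\,m(G)}{\chi\,(4\pi Dt)^{\f n2}}\,e^{-\f{|x|^2}{4Dt}}\Big|\le C\,t^{-\f n2-\kappa+\ep}.
\ee
\end{theorem}

\begin{rmk}
The constants do not depend on $\Lambda$, so (\ref{mainv}) and (\ref{mainb}) hold for all $t\ge t_0$ for every thermodynamic limit of the quantities involved. We do not need to construct the infinite dynamics. If $F$ is a probability density, $m(F)$ is the mean number of particles which the state $F\mu$ has in excess of $\mu$. To leading order this is all that the gas remembers of the perturbation. Formula (\ref{mainb}) is the analogue of (\ref{one}), with the functional $m$ in the role of $\mathfrak M$.
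\end{rmk}

\begin{rmk}
The exponent $\kappa$ in (\ref{maina}) cannot be increased. If $m(F)\neq0$, the leading terms given by (\ref{maina}) for $S(t)\tau_yF$ and for $\tau_yS(t)F$, which are the same function, differ by a multiple of $Y(p_t)-\tau_yY(p_t)$. By Lemma \ref{lin} its norm is of order $t^{-\f n4-\f12}$. This settles the case $n\ge2$, for every $V$. For $n=1$, take $V=0$ and the second order Wiener-It\^o integral $F=Y(\phi)^2-\sum_j\phi(x_j)^2$ with $\int\phi\ne0$. Then $\bE F=m(F)=0$ and $\|S(t)F\|$ is of order $t^{-\f12}$.
\end{rmk}

The outline of the proof comes from \cite{jlqy} (see also \cite{gu,gy}). One localizes $S(t)F$ at the diffusive scale by conditional expectations, replaces $F$ by an average of its translates, and applies a Boltzmann-Gibbs principle to this average. Each of these steps needs a different argument here. In the localization, the transport of particles across a surface and the forces acting through it must both be absorbed by a dissipation which only involves the velocities. The other two steps usually rest on spectral gaps in canonical ensembles, entropy estimates and the equivalence of ensembles. We use none of these. We derive both steps from the Bochner identity for birth and death dynamics of Kondratiev and Lytvynov \cite{kl} and of Boudou, Caputo, Dai Pra and Posta \cite{bcdp}. That positive definiteness gives a spectral gap for these dynamics at every activity was observed by Kondratiev, Kuna and Ohlerich \cite{kko}. Our use of the identity is in the spirit of Helffer and Sj\"ostrand \cite{hs} and of Brascamp and Lieb \cite{bl}. For recent static applications of such ideas to Gibbs point processes, see \cite{gj,wl}.

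The paper is organized as follows. Section 2 collects the properties of $\mu$ and $S(t)$ that we need, including the Bochner identity. In Section 3 we prove two inequalities for the Gibbs measure. Section 4 is devoted to the localization of solutions and to the decay of their gradients. Theorem \ref{main} is proven in Section 5.

\section{Preliminaries}

From now on (\ref{ass}) is assumed, $p>2$ is fixed and $\Lambda$ is large. Constants are independent of $\Lambda$ and $t$ unless otherwise stated. We write $\w{x}=(1+|x|^2)^{1/2}$, $\w{\cdot,\cdot}$ for the scalar product of $L^2(\mu)$, and $\|\cdot\|_{L^q}$ for norms of functions on $\bT$. Let $c=1-e^{-V}$ on $\bT$. Its Fourier coefficients converge uniformly to the integral in (\ref{ass}) as $\Lambda\to\infty$. Hence there is $\theta\in[0,1[$ such that
\be\label{pos}
z\iint c(x-y)\,\phi(x)\phi(y)\,dx\,dy\ge-\theta\,\|\phi\|_{L^2}^2
\ee
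for all real $\phi$.

\subsection{The Gibbs measure}
Functions of the configuration $\omega$ are symmetric in the particles, and $\omega+(x,v)$ denotes $\omega$ with one more particle. The conditional intensity of $\mu$ is
\[
r_x(\omega)=z\exp\Big(-\sum_jV(x-x_j)\Big)\le z .
\]
The definition of $\mu$ gives the Georgii-Nguyen-Zessin formula
\be\label{gnz}
\bE\sum_ju\big(x_j,v_j,\omega-(x_j,v_j)\big)=\bE\iint u(x,v,\omega)\,r_x(\omega)\,dx\,\gamma(dv).
\ee
By iteration, the $k$-point correlation functions are at most $z^k$. So for $\phi\ge0$ all moments of $\sum_j\phi(x_j,v_j)$ are bounded by those of the Poisson process of intensity $z\,dx\,\gamma(dv)$.

Let $\varpi$ be the periodization of $\w{x}^{-n-1}$, which is comparable to $\w{x}^{-n-1}$ on $\bT$. We measure the local density by
\[
\nu(x)=\sum_j\varpi(x-x_j).
\]
For every $\lambda>0$ one has
\be\label{nu}
\bE e^{\lambda\nu(x)}\le C_\lambda,\qquad \nu(x)\le C\w{x-y}^{n+1}\nu(y),\qquad r_x\ge ze^{-C\nu(x)} .
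\ee
In particular $C^{-1}\le\rho=\bE r_x\le z$.

Let $\Pi$ be the average over all velocities, and $A_R$ the conditional expectation given the particles in $B_R$, with $A_R=1$ for $R\ge\Lambda/2$. These projections commute. We write $\na_x$ and $\na_v$ for the gradients in all positions and all velocities, and $\na=(\na_x,\na_v)$. The Gaussian Poincar\'e inequality reads
\be\label{gauss}
\|f-\Pi f\|\le\|\na_vf\| .
\ee

\subsection{The semigroup}
With adjoints taken in $L^2(\mu)$,
\be\label{sector}
P=\na_v^*\na_v+T,\qquad T=\na_v^*\na_x-\na_x^*\na_v,\qquad\text{so}\quad |\w{Pf,g}|\le2\|\na f\|\,\|\na g\| .
\ee
The adjoint $S(s)^*$ is the Markov semigroup of (\ref{sde}). It is conjugate to $S(s)$ by the reversal of velocities, so every estimate proved below for $S(s)$ also holds for $S(s)^*$. Both are contractions of each $L^q(\mu)$ and commute with translations.

Let $\vC$ be the algebra of functions which are smooth on each $N$-particle space and whose derivatives of order $k\ge0$ are bounded by $C_k^{N+1}(1+\sum_j|v_j|)^{C_k}$. Here $C_k$ may depend on the function and on $\Lambda$. The noise in (\ref{sde}) is additive and the derivatives of the drift are $O(N)$. Hence the derivatives of the stochastic flow are bounded by $e^{C_k(N+1)(1+s)}$, and $\vC$ is invariant under $S(s)$. Because of the factor $1/N!$ in $\mu$, all differentiations and integrations by parts below are legitimate in $\vC$.

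The class $\vC$ contains the functions with bounded derivatives of finitely many sums $\sum_j\phi(x_j,v_j)$, $\phi\in C_0^\infty(B_{R_0}\times\bR^n)$. These are dense in the space of $L^p$ functions of the particles in $B_{R_0}$. It therefore suffices to prove Theorem \ref{main} for $F,G\in\vC$.

\subsection{The Bochner identity}
In this subsection and in Section 3, functions depend only on the positions. We shall also need conditioned and tilted versions of $\mu$. So let us consider any finite point process in a subset of $\bT$ which satisfies (\ref{gnz}) with a bounded positive intensity $r_x(\omega)$. Put
\[
r_{xy}=r_x(\omega)\,r_y(\omega+x)=r_{yx},\qquad \|u\|_r^2=\bE\int|u(x,\omega)|^2r_x\,dx,
\]
\[
a_xf(\omega)=f(\omega+x)-f(\omega),\qquad a^*u=\sum_ju(x_j,\omega-x_j)-\int u(x,\omega)\,r_x\,dx .
\]
By (\ref{gnz}), $\w{f,a^*u}=\bE\int a_xf\,u\,r_x\,dx$. The birth and death operator is $\vN=a^*a$. Again by (\ref{gnz}), $\|(\vN-N)f\|\le C_\Lambda\|(N+1)^{1/2}f\|$. So $\vN$ is selfadjoint on the domain of the multiplication by $N$, and its form domain contains $L^p$. Its kernel consists of the constants.

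\begin{lemma}[\cite{kl,bcdp}]\label{boch}
For $h\in D(\vN)$ and every bounded function $\vartheta(x)$,
\begin{align*}
\w{\vN h,a^*(\vartheta\,ah)}={}&\bE\int\vartheta(x)\,|a_xh|^2r_x\,dx+\bE\iint\vartheta(y)\,(r_xr_y-r_{xy})\,a_xh\,a_yh\,dx\,dy\\
&+\bE\iint\vartheta(y)\,|a_xa_yh|^2r_{xy}\,dx\,dy .
\end{align*}
\end{lemma}
\pf All terms are continuous for the norm $\|(N+1)h\|$, so we may take $h$ bounded and vanishing for large $N$. Write $u_x=a_xh$ and $u'_y=\vartheta(y)u_y$. Then
\[
a_y(a^*u)=u_y+\int u_x\big(r_x(\omega)-r_x(\omega+y)\big)dx+\sum_j(a_yu_{x_j})(\omega-x_j)-\int a_yu_x\;r_x(\omega+y)\,dx .
\]
Multiply by $u'_yr_y$, integrate in $y$ and take expectations. The first two terms give the first two terms of the statement. By (\ref{gnz}), the last two give $\bE\iint a_yu_x\,\big(u'_y(\omega+x)-u'_y(\omega)\big)\,r_{xy}\,dx\,dy$. \ef

Suppose that $r_{xy}=r_xr_y\,e^{-V(x-y)}$ and $r\le z'$, with $\theta z'<z$. Lemma \ref{boch} with $\vartheta=1$ and (\ref{pos}) give $\vN^2\ge(1-\theta z'/z)\vN$. Hence $\vN$ has a spectral gap, and
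\be\label{poinc}
\Var f\le C\,\|af\|_r^2
\ee
on the form domain. This applies to $\mu$, to the conditional law of the particles outside $B_R$ given those inside, and to the probability proportional to $e^{Y(\phi)}\mu$ when $\|\phi\|_{L^\infty}$ is small.

\begin{lemma}\label{lin}
One has $C^{-1}\|\phi\|_{L^2}\le\|Y(\phi)\|\le C\|\phi\|_{L^2}$, and in particular $C^{-1}\le\chi\le C$. For $q<\infty$, $\|Y(\phi)\|_q\le C_q(\|\phi\|_{L^2}+\|\phi\|_{L^\infty})$.
\end{lemma}
\pf Since $a_xY(\phi)=\phi(x)$, the upper bound is (\ref{poinc}). The lower bound follows from $\w{\vN Y(\phi),Y(\phi)}=\rho\|\phi\|^2_{L^2}$ and from $\|\vN Y(\phi)\|\le C\|\phi\|_{L^2}$, which is given by Lemma \ref{boch}. The second derivative of $\lambda\mapsto\ln\bE e^{\lambda Y(\phi)}$ is the variance of $Y(\phi)$ under a tilted measure. By (\ref{poinc}) it is at most $C\|\phi\|_{L^2}^2$ for $|\lambda|\,\|\phi\|_{L^\infty}\le C^{-1}$. This gives the last assertion. \ef

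\section{Two inequalities for the Gibbs measure}

Let $t\le\Lambda$ be a large parameter. We fix $0<\delta<\f1{4n+14}$ and introduce three lengths close to $\sqrt t$:
\be\label{scales}
L=t^{\f12+\delta},\qquad \ell=t^{\f12-\delta},\qquad K=t^{\f12-(2n+7)\delta}.
\ee
For $g\in L^p$ define
\[
[g]^2=\inf_u\Big\{\|ag-u\|_r^2+\bE\int|\na_xu(x,\omega)|^2dx\Big\},
\]
where the infimum is over measurable $u$ such that $u(\cdot,\omega)\in H^1_0(B_{2L})$ for all $\omega$. For such $u$,
\be\label{dir}
\int|u|^2dx\le CL^2\int|\na_xu|^2dx .
\ee
We shall see in Lemma \ref{semi} that $[g]$ is essentially bounded by $\|\na_xg\|$ when $g$ is localized at the diffusive scale.

\subsection{A Boltzmann-Gibbs inequality}
We consider superpositions $\Gamma=\int_\bT\Gamma_w\,dw$, where $\Gamma_w$ is bounded in $L^p$ and depends mostly on the particles near $w$. Their size is measured by
\be\label{A}
\sA^2=\int_\bT\big\|\w{\cdot-w}^{n+1}\,a\Gamma_w\big\|_r^2\,dw .
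\ee
Set $c_L=L^{1/2}$ if $n=1$, and $c_L=(\ln L)^{1/2}$ if $n\ge2$.

\begin{prop}\label{BG}
(1) One has $\Var\Gamma\le C\sA^2$, and for smooth $\psi$
\be\label{BG1}
\Big|\Cov(\Gamma,Y(\psi))-\int m(\Gamma_w)\,\psi(w)\,dw\Big|\le C\sA\,\|\na\psi\|_{L^2}.
\ee
(2) If $|\Cov(\Gamma,Y(\psi))|\le\sB\,\|\na\psi\|_{L^2}$ for all smooth $\psi$, then for all $g\in L^p$
\[
|\Cov(\Gamma,g)|\le C(c_L\sA+\sB)\,[g].
\]
\end{prop}
\pf Let $h_w=\vN^{-1}(\Gamma_w-\bE\Gamma_w)$ and $\varrho(x)=(1+\alpha|x-w|)^{n+1}$, with $\alpha>0$ small. We apply Lemma \ref{boch} to $h_w$ with $\vartheta=\varrho^2$. The left-hand side is at most $\|\varrho\,a\Gamma_w\|_r\|\varrho\,ah_w\|_r$. The second term on the right is the quadratic form with kernel $c(x-y)\varrho(y)/\varrho(x)$, evaluated at $r\varrho\,ah_w$. Since $|\varrho(y)/\varrho(x)-1|\le C\alpha\w{x-y}^{n+1}$, Schur's test and (\ref{pos}) bound it below by $-(\theta+C\alpha)\|\varrho\,ah_w\|_r^2$. We fix $\alpha$ such that $\theta+C\alpha<1$. Using the symmetry of the last term in $x$ and $y$, we obtain
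\be\label{CT}
\|\varrho\,ah_w\|_r^2+\bE\iint\varrho(x)\varrho(y)\,|a_xa_yh_w|^2r_{xy}\,dx\,dy\le C\|\varrho\,a\Gamma_w\|_r^2 .
\ee

(1) Since $\w{x}^{-2n-2}$ is integrable, the Cauchy-Schwarz inequality in $w$ gives $\|a\Gamma\|_r\le C\sA$, and (\ref{poinc}) bounds the variance. Put $b_w(x)=\bE(r_x\,a_xh_w)$. Then $\Cov(\Gamma_w,Y(\psi))=\int b_w\psi\,dx$, and in particular $m(\Gamma_w)=\int b_w\,dx$. The left-hand side of (\ref{BG1}) is at most $\iint|b_w(x)|\,|\psi(x)-\psi(w)|\,dx\,dw$. We conclude by the Cauchy-Schwarz inequality, because
\[
\iint\w{x-w}^{2n+2}b_w(x)^2\,dx\,dw\le C\sA^2,\qquad \iint\f{|\psi(x)-\psi(w)|^2}{\w{x-w}^{2n+2}}\,dx\,dw\le C\|\na\psi\|^2_{L^2}.
\]

(2) Let $h=\int h_w\,dw$ and $b(x,\omega)=r_x\,a_xh$. By (\ref{CT}), $\|ah\|_r\le C\sA$. For $k\in\f{2\pi}\Lambda\bZ^n$ set $\hat b(k)=\int e^{-ik\cdot x}b\,dx$. We claim that
\be\label{varb}
\Var\hat b(k)\le C\sA^2 .
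\ee
Indeed,
\[
|a_y\hat b(k)|\le\int r_x(\omega+y)\,|a_xa_yh|\,dx+\int c(x-y)\,r_x\,|a_xh|\,dx .
\]
The norm $\|\cdot\|_r$ of the second term is at most $C\|ah\|_r$. The function $\w{x-w}^{-n-1}\w{y-w}^{-n-1}$ is integrable in $(x,w)$, so the square of the first term is at most
\[
C\iint\w{x-w}^{n+1}\w{y-w}^{n+1}\,r_x(\omega+y)\,|a_xa_yh_w|^2\,dx\,dw .
\]
Now (\ref{varb}) follows from (\ref{poinc}) and (\ref{CT}).

For $u$ as in the definition of $[g]$, we write
\[
\Cov(\Gamma,g)=\bE\int b\,a_xg\,dx=\bE\int b\,(a_xg-u)\,dx+\int\bE b\;\bE u\,dx+\bE\int(b-\bE b)\,u\,dx .
\]
The first term is bounded by $C\sA\|ag-u\|_r$. The second is $\Cov(\Gamma,Y(\bE u))$, so it is bounded by $\sB(\bE\int|\na_xu|^2)^{1/2}$. By Parseval's formula and (\ref{dir}), the square of the third is at most
\[
C\,\Lambda^{-n}\sum_k\f{\Var\hat b(k)}{L^{-2}+|k|^2}\;\;\bE\int|\na_xu|^2dx .
\]
The frequencies $|k|>1$ contribute at most $\bE\int b^2dx\le C\sA^2$ to the first factor. By (\ref{varb}) and $L\le\Lambda$, the others contribute at most $Cc_L^2\sA^2$. \ef

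Here are two examples. If $g\in L^p$ depends only on the particles in $B_{R_0}$, then (\ref{gnz}) and H\"older's inequality give $\|\w{\cdot}^{n+1}ag\|_r\le C\|g\|_p$. The proof above shows that $|m(g)|\le C\|g\|_p$. For $\Gamma_w=\phi(w)\tau_wg$ one has $\sA\le C\|\phi\|_{L^2}\|g\|_p$ and $m(\Gamma_w)=m(g)\phi(w)$.

Next, $Y(\phi)$ is the superposition of the functions $Y(\phi\one_{w+B_{1/2}})$, with $\sA\le C\|\phi\|_{L^2}$. By translation invariance $m(Y(\phi))=\chi\int\phi\,dx$. As $\|\psi-\one_{B_{1/2}}*\psi\|_{L^2}\le C\|\na\psi\|_{L^2}$, (\ref{BG1}) gives
\be\label{YY}
\Big|\w{Y(\phi),Y(\psi)}-\chi\int\phi\psi\,dx\Big|\le C\|\phi\|_{L^2}\|\na\psi\|_{L^2}.
\ee

\subsection{Translations}
The second inequality says that a function with small $[g]$ is almost invariant under translations of length $K$.

\begin{prop}\label{trans}
For $t$ large, $y\in B_K$, $g\in L^p$ and every $M$,
\[
\|g-\tau_yg\|\le C\ell\,[g]+Ct^{-\delta/2}\|g\|+C_Mt^{-M}\|g\|_p .
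\]
\end{prop}
\pf Cover $B_{2L}$ by at most $C(L/\ell)^n$ disjoint cubes $\square_i$ of side $\ell$, and let $X_i$ be the number of particles in $\square_i$. We shall condition on a noisy observation of $X=(X_i)$. Put $\sigma^2=\ell^{n+2}L^{-2}$, which tends to infinity with $t$. Let $Z_i$ be real random variables, independent of each other and of $\omega$, with density $\pi(\zeta)$ proportional to $e^{-\w{\zeta/\sigma}}$. Set $W=X+Z$.

{\bf 1. The observation nearly determines $g$.} We show that
\be\label{cond}
\bE\Var(g\,|\,W)\le C\ell^2[g]^2 .
\ee
Given $W$, the law of $\omega$ is proportional to $\prod_i\pi(W_i-X_i)\,\mu$. We mark with a tilde the objects attached to it. Its intensity is $\tilde r_x=r_x\,\pi(Z_i-1)/\pi(Z_i)$ on $\square_i$ and $\tilde r_x=r_x$ elsewhere, so $\tilde r\le e^{1/\sigma}r$. Moreover
\[
\tilde r_x\tilde r_{x'}-\tilde r_{xx'}=\tilde r_x\tilde r_{x'}\Big(c(x-x')+\big(1-c(x-x')\big)\sum_i\lambda_i\one_{\square_i}(x)\one_{\square_i}(x')\Big),
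\]
where $\lambda_i=1-\pi(Z_i)\pi(Z_i-2)/\pi(Z_i-1)^2$. The second derivative of $\w{\zeta/\sigma}$ is $\sigma^{-2}\w{\zeta/\sigma}^{-3}$, hence
\[
C^{-1}\sigma^{-2}\w{Z_i/\sigma}^{-3}\le\lambda_i\le\sigma^{-2}.
\]
Lemma \ref{boch}, (\ref{pos}) and Schur's test give
\be\label{BL}
\tilde\bE(\tilde\vN h)^2\ge\big(1-\theta e^{1/\sigma}-C\sigma^{-2}\big)\|ah\|_{\tilde r}^2+\tilde\bE\sum_i\lambda_i\Big(\int_{\square_i}\tilde r_x\,a_xh\,dx\Big)^2 .
\ee
For large $t$ the first coefficient is at least $(1-\theta)/2$, and we can take $h=\tilde\vN^{-1}(g-\tilde\bE g)$. Let $u$ be as in the definition of $[g]$, let $u_i(\omega)$ be its mean on $\square_i$, and put $\bar u=\sum_iu_i\one_{\square_i}$. Then
\[
\Var(g\,|\,W)=\tilde\bE\int(a_xg-\bar u)\,a_xh\,\tilde r_x\,dx+\tilde\bE\sum_iu_i\int_{\square_i}\tilde r_x\,a_xh\,dx .
\]
The left-hand side of (\ref{BL}) is also equal to $\Var(g\,|\,W)$. The Cauchy-Schwarz inequality therefore yields
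\[
\Var(g\,|\,W)\le C\|ag-\bar u\|^2_{\tilde r}+\tilde\bE\sum_iu_i^2/\lambda_i .
\]
We average over $W$. Under the joint law, $\lambda_i$ is independent of $\omega$ and $\bE\lambda_i^{-1}\le C\sigma^2$. By the Poincar\'e inequality in each cube and (\ref{dir}),
\[
\bE\Var(g\,|\,W)\le C\|ag-u\|_r^2+C\big(\ell^2+\sigma^2\ell^{-n}L^2\big)\,\bE\int|\na_xu|^2dx .
\]
This is (\ref{cond}), by the choice of $\sigma$.

{\bf 2. The noise hides the translation.} Write $\bE(g\,|\,W)=\Phi(W)$, and let $g_1(\omega)$ be the average of $\Phi(X+Z)$ over $Z$. By Jensen's inequality and (\ref{cond}), $\|g-g_1\|\le C\ell[g]$ and $\|g_1\|_p\le\|g\|_p$. It remains to estimate $g_1-\tau_yg_1$.

Let $\xi_i=\tau_yX_i-X_i=Y(\one_{\square_i+y}-\one_{\square_i})$. By Lemma \ref{lin}, for every $q<\infty$,
\[
\Big\|\sum_i\xi_i^2/\sigma^2\Big\|_q\le C_q(L/\ell)^nK\ell^{n-1}\sigma^{-2}=C_qt^{-2\delta}.
\]
So the event $\{\sum_i\xi_i^2/\sigma^2>t^{-\delta}\}$ has probability $O(t^{-M})$ for all $M$. By H\"older's inequality it contributes at most $C_Mt^{-M}\|g\|_p$ to $\|g_1-\tau_yg_1\|$.

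Fix $\omega$ outside this event. Then $\tau_yg_1-g_1$ is the average over $Z$ of
\[
\Phi(X+Z)\Big(\prod_i\f{\pi(Z_i-\xi_i)}{\pi(Z_i)}-1\Big).
\]
The factors of the product are independent, have mean $1$, and differ from $1$ by at most $C|\xi_i|/\sigma$. So the product has variance at most $Ct^{-\delta}$. By the Cauchy-Schwarz inequality, these configurations contribute at most $Ct^{-\delta}\,\bE\Phi(W)^2\le Ct^{-\delta}\|g\|^2$ to $\|g_1-\tau_yg_1\|^2$. \ef

\section{Localization and gradient estimates for the KFP semigroup}

We write $O(R^{-\infty})$ for a quantity which is $O(R^{-M})$ for every $M$. Consider a family of functions $F\in\vC$ indexed by $t$, by $\Lambda\ge t$ and possibly by other parameters. We call it \emph{localized} if $\|F\|_p\le Ct^C$ and if, for every $\delta'>0$,
\[
\|F-A_RF\|=O(R^{-\infty})\qquad\text{for }R\ge t^{\f12+\delta'},
\]
uniformly in the parameters. The constants below depend on the family only through these bounds. The notation $X\lesssim X'$ means that $X\le C_{\ep,M}(t^\ep X'+t^{-M})$ for all $\ep,M>0$. In this section $f_s=S(s)F$. Recall that
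\be\label{energy}
2\int_0^t\|\na_vf_s\|^2ds\le\|F\|^2 .
\ee

\subsection{Dense clusters}
The Hessian of $H$ is large only where many particles gather. Such places carry very little of the dissipation.

\begin{lemma}\label{dense}
For $\ep>0$ and $\tau\ge t$, let
\[
\mathcal B(s)=\bE\sum_j\nu(x_j)^2\,\one_{\{\nu(x_j)>(\tau+|x_j|)^\ep\}}\,|\na_{v_j}f_s|^2 .
\]
Then $\int_0^t\mathcal B(s)\,ds\le C_{\ep,M}\,\tau^{-M}\|F\|_p^2$ for all $F\in\vC$ and all $M$.
\end{lemma}
\pf For a large integer $k$ let $\Xi=\int\varpi(y)\nu(y)^kdy$. By (\ref{nu}), $\nu(x)^k\le C_k\w{x}^{n+1}\Xi$. Hence
\[
\mathcal B(s)\le C_k\,\tau^{n+1-\ep(k-2)}\,\bE\big(\Xi\,|\na_vf_s|^2\big).
\]
Since $|T\nu(y)|\le C\sum_j|v_j|\varpi(y-x_j)$, both $\Xi$ and $T\Xi$ are bounded in every $L^q(\mu)$, $q<\infty$. As $\Xi$ does not depend on the velocities,
\[
\f d{ds}\bE(\Xi f_s^2)=-2\,\bE\big(\Xi\,|\na_vf_s|^2\big)+\bE\big(f_s^2\,T\Xi\big).
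\]
Integrating and using H\"older's inequality, we get $\int_0^t\bE(\Xi|\na_vf_s|^2)\,ds\le C_kt\|F\|_p^2$. It remains to take $k$ large. \ef

\subsection{Localization}
Set
\[
e(s,R)=\|f_s-A_Rf_s\|^2,\qquad Q(s,R)=\bE\sum_{x_j\notin B_R}|\na_{v_j}f_s|^2 .
\]
Both functions are nonincreasing in $R$ and vanish for $R\ge\Lambda/2$.

\begin{prop}\label{loc}
If $F$ is localized, so is the family $(f_s)_{0\le s\le t}$. Moreover, for every $\delta'>0$, $\int_0^tQ(s,R)\,ds=O(R^{-\infty})$ for $R\ge t^{\f12+\delta'}$.
\end{prop}
\pf Fix $s$ and $0<R<\Lambda/2$, and write $f=f_s$, $B=B_R$ and $f^\perp=f-A_Rf$. Split $\omega=\omega'+\omega''$ into the particles inside and outside $B$. Then $A_Rf=g(\omega')$, where
\be\label{g}
g(\omega')=\f{\int f(\omega'+\omega'')\,e^{-H(\omega'+\omega'')}\,\mathbb P(d\omega'')}{\int e^{-H(\omega'+\omega'')}\,\mathbb P(d\omega'')}
\ee
and $\mathbb P$ is the Poisson process of intensity $z\,dx\,\gamma(dv)$ outside $B$. Formula (\ref{g}) makes sense for every configuration $\omega'$ in $\bT$ and defines $g\in\vC$. The function $A_Rf$ is piecewise smooth and jumps when a particle crosses $\partial B$. Below, $T$ acts on it pointwise, away from the jumps.

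The function $\na_v^*\na_vA_Rf$ depends only on $\omega'$, so it is orthogonal to $f^\perp$. Thus $\w{\na_v^*\na_vf,f^\perp}=\|\na_vf^\perp\|^2\ge Q$, and
\be\label{de}
\partial_se+2Q\le-2\w{Tf,f^\perp}=-\bE\,T\big((f^\perp)^2\big)-2\w{TA_Rf,f^\perp}.
\ee

{\bf 1. Transport across $\partial B$.} Add to $\omega$ a particle $(x,v)$ with $x\in\partial B$. According to whether it is counted inside or outside, $f^\perp$ takes the value
\[
f_{\rm in}=f(\omega+(x,v))-g(\omega'+(x,v))\quad\text{or}\quad f_{\rm out}=f_{\rm in}+h,
\]
where $h=g(\omega'+(x,v))-g(\omega')$. Formula (\ref{g}) shows that
\be\label{ce}
A_R\big(r_x\,f(\cdot+(x,v))\big)=g(\omega'+(x,v))\,A_R(r_x).
\ee
In other words $A_R(r_xf_{\rm in})=0$. Since $h$ depends only on $\omega'$,
\be\label{jump}
\bE\,r_x(f_{\rm out}^2-f_{\rm in}^2)=\bE\,r_xh^2 .
\ee
Let $\int_\partial$ denote integration over $\partial B\times\bR^n$ with respect to $dS(x)\gamma(dv)$, and let $\mathbf n$ be the outer normal. We use the divergence theorem, then (\ref{jump}), then Gaussian integration by parts:
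\[
-\bE\,T\big((f^\perp)^2\big)=\int_\partial(v\cdot\mathbf n)\,\bE\,r_xh^2=2\int_\partial\bE\,r_x\,h\;\mathbf n\cdot\na_vh .
\]
Differentiating (\ref{ce}) in $v$, and using Jensen's inequality and (\ref{gnz}), we find
\[
\int_\partial\bE\,r_x|\na_vh|^2\le\int_\partial\bE\,r_x|\na_vf(\omega+(x,v))|^2=|\partial_RQ| .
\]
For $R'\ge R$, with the same function $g$, one has $e(s,R')\le\bE|f(\omega)-g(\omega|_{B_{R'}})|^2$, and equality holds at $R'=R$. The shell $B_{R'}\setminus B_R$ contains two or more particles with a weight $O((R'-R)^2)$. So the right derivative of this upper bound at $R$ is $\int_\partial\bE\,r_x(f_{\rm in}^2-f_{\rm out}^2)$. By (\ref{jump}), $\int_\partial\bE\,r_xh^2\le|\partial_Re|$ wherever the monotone function $e(s,\cdot)$ is differentiable. Therefore, for almost every $R$,
\be\label{flux}
-\bE\,T\big((f^\perp)^2\big)\le2\,|\partial_Re|^{\f12}\,|\partial_RQ|^{\f12}.
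\ee

{\bf 2. Forces through $\partial B$.} One has
\[
TA_Rf=(Tg)(\omega')-\sum_{y\in\omega''}b(y),\qquad b(y)=\sum_{x_j\in B}\na V(x_j-y)\cdot\na_{v_j}g(\omega'),
\]
where $y$ runs over the positions of the outer particles. The first term is orthogonal to $f^\perp$. Let $1\le d\le R$. Split $b=b_1+b_2$ according to whether $|x_j-y|_\infty<d$ or not, and put $U_i=(1-A_R)\sum_{y\in\omega''}b_i(y)$. Then $-\w{TA_Rf,f^\perp}=\w{U_1+U_2,f^\perp}$.

By (\ref{poinc}) for the conditional law, $\|U_i\|^2\le C\,\bE\int_{\bT\setminus B}b_i^2\,dy$. Since $\varpi*\varpi\le C\varpi$, for any numbers $\alpha_j$ one has
\[
\int\Big(\sum_{x_j\in B}\varpi(x_j-y)\,\alpha_j\Big)^2dy\le C\sum_{x_j\in B}\alpha_j^2\sum_{x_i\in B}\varpi(x_j-x_i).
\]
The inner sum depends only on $\omega'$ and is at most $\nu(x_j)$. Also, by (\ref{g}), $\na_{v_j}g$ is the conditional mean of $\na_{v_j}f$. Jensen's inequality and the decay of $\na V$ give
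\begin{align}
\|U_1\|^2&\le C\,\bE\sum_{x_j\in B_R\setminus B_{R-d}}\nu(x_j)|\na_{v_j}f|^2,\label{U1}\\
\|U_2\|^2&\le C_Md^{-M}\,\bE\sum_{x_j\in B_R}\nu(x_j)|\na_{v_j}f|^2 .\label{U2}
\end{align}
Finally $U_1$ depends only on the particles in $B_{R+d}$, so
\be\label{U3}
|\w{U_1,f^\perp}|\le\|U_1\|\,\big(e(s,R)-e(s,R+d)\big)^{\f12}.
\ee

{\bf 3. Integration in $R$.} Let $R_*\ge t^{\f12+\delta'}$ and $I=[R_*,3R_*]$. Choose $\ep=\f{2\delta'}{3(1+2\delta')}$, $d=R_*^\ep$ and $\lambda=d^2\sqrt t$, so that $d\le\lambda\le R_*^{1-\ep}$. We apply Lemma \ref{dense} with $\tau=R_*^2$ and the exponent $\ep/2$. It allows us to replace $\nu(x_j)$ by $Cd$ in (\ref{U1}) and (\ref{U2}), up to the error $\mathcal B(s)$. Combining (\ref{de}) with (\ref{flux})--(\ref{U3}), we get for almost every $R\in I$
\begin{align*}
\partial_se+2Q\le{}&2\,|\partial_Re|^{\f12}|\partial_RQ|^{\f12}\\
&+Cd^{\f12}\big(Q(s,R-d)-Q(s,R)\big)^{\f12}\big(e(s,R)-e(s,R+d)\big)^{\f12}+\mathcal R(s).
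\end{align*}
Here $\mathcal R(s)=C_M\|F\|\big(\mathcal B(s)+d^{-M}\|\na_vf_s\|^2\big)^{1/2}$ with $M$ arbitrary. By (\ref{energy}) and Lemma \ref{dense}, its integral over $[0,t]$ is smaller than any given power of $R_*^{-1}$ if $M$ is large. The inequality is trivial when $R>\Lambda/2$.

Let $\alpha(R)=e^{-|R-2R_*|/\lambda}$. If $q\ge0$ is nonincreasing, a change of variables gives, for $0<d'\le\lambda$,
\[
\f1{d'}\int_I\alpha(R)\big(q(R-d')-q(R+d')\big)\,dR\le\f C\lambda\int_I\alpha q\,dR+Ce^{-R_*/\lambda}q(0).
\]
By Fatou's lemma the same bound holds for $\int_I\alpha|q'|\,dR$. Put $\mathbf e(s)=\int_I\alpha e\,dR$ and $\mathbf Q(s)=\int_I\alpha Q\,dR$. We multiply the differential inequality by $\alpha$, integrate over $I$, and use the Cauchy-Schwarz and Young inequalities. This gives
\[
\mathbf e'+2\mathbf Q\le\mathbf Q+Cd^3\lambda^{-2}\,\mathbf e+\mathcal R_1(s),\qquad\int_0^t\mathcal R_1\,ds=O(R_*^{-\infty}).
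\]
Now $d^3\lambda^{-2}\le t^{-1}$, and $\mathbf e(0)=O(R_*^{-\infty})$ because $F$ is localized. Gronwall's lemma shows that $\sup_{s\le t}\mathbf e(s)$ and $\int_0^t\mathbf Q\,ds$ are $O(R_*^{-\infty})$. By monotonicity, $e(s,3R_*)\le C\mathbf e(s)$ and $Q(s,3R_*)\le C\mathbf Q(s)$. Since $\delta'$ is arbitrary and $\|f_s\|_p\le\|F\|_p$, the proposition follows. \ef

\subsection{Gradient estimates}

\begin{prop}\label{grad}
If $F$ is localized, then $\|\na S(s)F\|\lesssim s^{-\f12}\|F\|$ for $1\le s\le t$.
\end{prop}
\pf Let $H''$ be the Hessian of $H$ in all positions. The $i$-th component of $H''\na_vf$ is $\sum_{j\ne i}V''(x_i-x_j)(\na_{v_i}f-\na_{v_j}f)$. The Cauchy-Schwarz inequality, (\ref{nu}) and the decay of $V''$ give
\[
|H''\na_vf|^2\le C\sum_j\nu(x_j)^2|\na_{v_j}f|^2 .
\]
By Lemma \ref{dense} with $\tau=t$, we may replace $\nu(x_j)$ by $(t+|x_j|)^\ep$ after integration in time. By Proposition \ref{loc}, applied on dyadic shells, the particles outside $B_t$ then contribute $O(t^{-\infty})$. Hence, for $1\le s\le t$,
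\be\label{hess}
\int_{s-1}^s\|H''\na_vf_{s'}\|^2ds'\lesssim\int_{s-1}^s\|\na_vf_{s'}\|^2ds' .
\ee

We now use the functional of H\'erau \cite{h} (see also \cite{v}). For $0\le u\le1$ and $f=f_{s-1+u}$, let
\[
\Psi(u)=8u\|\na_vf\|^2+4u^2\w{\na_vf,\na_xf}+u^3\|\na_xf\|^2 .
\]
The quadratic form $8X^2+4XX'+X'^2$ is positive definite. One has $[\na_v,P]=\na_v+\na_x$ and $[\na_x,P]=-H''\na_v$. In $\Psi'$, the terms with two derivatives of $f$ add up to
\[
-2\big(8u\|\na_v^2f\|^2+4u^2\w{\na_v^2f,\na_v\na_xf}+u^3\|\na_v\na_xf\|^2\big)\le0 .
\]
The remaining terms are at most
\[
-u^2\|\na_xf\|^2+C\big(\|\na_vf\|+\|H''\na_vf\|\big)\big(\|\na_vf\|+u\|\na_xf\|\big).
\]
So $\Psi'\le C(\|\na_vf\|^2+\|H''\na_vf\|^2)$. With (\ref{hess}) and (\ref{energy}) we obtain
\be\label{reg}
\|\na f_s\|^2\lesssim\int_{s-1}^s\|\na_vf_{s'}\|^2ds',\qquad\int_1^t\|\na f_s\|^2ds\lesssim\|F\|^2 .
\ee
This proves the proposition for $s\le4$.

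For $s\ge3$ and $1\le s'\le s-1$, (\ref{sector}) gives
\[
\|\na_vf_s\|^2=\w{Pf_s,f_s}=\w{Pf_{s'},S(s-s')^*f_s}\le2\|\na f_{s'}\|\,\|\na S(s-s')^*f_s\| .
\]
Since $f_s$ is localized, the second estimate in (\ref{reg}) applies to both factors. Averaging over $s'$, we get $\|\na_vf_s\|^2\lesssim s^{-1}\|F\|^2$. The first estimate in (\ref{reg}) completes the proof. \ef

The next lemma connects these estimates with Section 3.

\begin{lemma}\label{semi}
If $f$ is localized, then $[\Pi f]\lesssim\|\na_xf\|$.
\end{lemma}
\pf The function $g=\Pi f$ is localized and $\|\na_xg\|\le\|\na_xf\|$. If $x\notin B_R$, then $a_xg=a_x(g-A_Rg)$. Denote by $N_R$ the number of particles in $B_R$. By (\ref{gnz}),
\[
\bE\int_{B_{2R}\setminus B_R}|a_xg|^2r_x\,dx\le2\,\bE\big((N_{2R}+z|B_{2R}|)\,(g-A_Rg)^2\big).
\]
For $R\ge L$ this is $O(R^{-\infty})$, by H\"older's inequality and interpolation between $L^2$ and $L^p$. Summing over dyadic shells,
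\be\label{tail}
\bE\int_{\bT\setminus B_L}|a_xg|^2r_x\,dx=O(t^{-\infty}).
\ee
Let $\Omega$ be the event that $\nu\le\ep\ln t$ on $B_{2L}$. By (\ref{nu}), $\mu(\Omega^c)=O(t^{-\infty})$, and on $\Omega$ one has $r_x\ge zt^{-C\ep}$ in $B_{2L}$. Adding a particle preserves $\Omega^c$, so
\[
\bE\Big(\one_{\Omega^c}\int_{B_L}|a_xg|^2r_x\,dx\Big)\le2\,\bE\big(\one_{\Omega^c}(N_L+z|B_L|)\,g^2\big)=O(t^{-\infty}).
\]
Take $u=\one_\Omega\,\zeta(x)\,a_xg$, where $\zeta\in C_0^\infty(B_{2L})$ is equal to $1$ on $B_L$, with $0\le\zeta\le1$ and $|\na\zeta|\le1$. Then $\|ag-u\|_r=O(t^{-\infty})$. By (\ref{gnz}), $\bE\int|\na_x(a_xg)|^2r_x\,dx=\|\na_xg\|^2$. Together with (\ref{tail}) this gives
\[
\bE\int|\na_xu|^2dx\le Ct^{C\ep}\|\na_xg\|^2+O(t^{-\infty}).
\]
As $\ep$ is arbitrary, the lemma follows. \ef

\section{Large-time behavior of solutions}

We keep the lengths (\ref{scales}). The space $L^2(\mu)$ is the orthogonal sum of the joint eigenspaces of the translations, indexed by the total momentum $k\in\f{2\pi}\Lambda\bZ^n$. They are invariant under $S(s)$ and $\Pi$. We first show that only small momenta survive.

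\begin{prop}\label{high}
If $F$ is localized and has no component with $|k|<1/K$, then $\|S(t)F\|=O(t^{-\infty})$.
\end{prop}
\pf Let $l$ be a positive integer and $f=S(t/l)F$. The mean of $|e^{ik\cdot y}-1|^2$ over $y\in B_K$ is bounded below for $|k|\ge1/K$. Hence
\[
\|\Pi f\|\le C\sup_{y\in B_K}\|\Pi f-\tau_y\Pi f\| .
\]
We apply Proposition \ref{trans} and absorb the term $Ct^{-\delta/2}\|\Pi f\|$ into the left-hand side. By (\ref{gauss}), Lemma \ref{semi} and Proposition \ref{grad},
\[
\|f\|\lesssim\|\na_vf\|+\ell\,[\Pi f]\lesssim\ell\,\|\na f\|\lesssim t^{-\delta}\|F\| .
\]
By Proposition \ref{loc}, $f$ satisfies the same assumptions as $F$. After $l$ steps we get $\|S(t)F\|\lesssim t^{-l\delta}\|F\|$, and $l$ is arbitrary. \ef

\begin{prop}\label{low}
Let $\Gamma$ be localized, with $\bE\Gamma=0$. Suppose that $\Pi\Gamma$ satisfies the assumptions of Proposition \ref{BG} (2), and that $\sA+\sB+\|\Gamma-\Pi\Gamma\|\le\beta\le Ct^C$. Then
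\[
\|S(s)\Gamma\|\lesssim c_L\,\beta\,(1+s)^{-\f12},\qquad0\le s\le t .
\]
\end{prop}
\pf For $s\le1$ it is enough to note that $\|\Gamma\|\le C\beta$, by Proposition \ref{BG} (1). For $s\ge1$, the function $f=S(s)^*S(s)\Gamma$ is localized. By (\ref{gauss}), Proposition \ref{BG} and Lemma \ref{semi},
\[
\|S(s)\Gamma\|^2=\w{\Gamma-\Pi\Gamma,f-\Pi f}+\Cov(\Pi\Gamma,\Pi f)\lesssim c_L\beta\,\|\na f\| .
\]
Proposition \ref{grad}, applied to $S(s)^*$, gives $\|\na f\|\lesssim s^{-1/2}\|S(s)\Gamma\|$, and the result follows. \ef

\noindent{\bf Proof of Theorem \ref{main} (a).} We may suppose that $F\in\vC$ and $\bE F=0$. Recall that $|m(F)|=|m(\Pi F)|\le C$.

Let $\eta$ be the function on $\bT$ with Fourier coefficients $\int e^{-ik\cdot x}\eta\,dx=\zeta(Kk)$, where $\zeta\in C_0^\infty(\bR^n)$ is real, even and equal to $1$ on the unit ball. Put $\phi_s=e^{sD\Delta}\eta$. The derivatives of order $M$ of $\zeta(\xi)e^{-sD|\xi|^2/K^2}$ are $O((\sqrt t/K)^M)$ for $s\le t$. By Poisson summation,
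\be\label{phi}
|\partial^\alpha\phi_s(x)|\le C_{\alpha,M}\,K^{-n-|\alpha|}\,\w{x/\sqrt t}^{-M},\qquad0\le s\le t .
\ee
Thus $\|\partial^\alpha\phi_s\|_{L^2}\le C\beta_{|\alpha|}$, where
\[
\beta_j=K^{-n-j}\,t^{\f n4}=t^{-\f n4-\f j2+O(\delta)}.
\]

{\bf 1. Averaging over translations.} Let $F_\eta=\int\eta(w)\,\tau_wF\,dw$. It is localized, since $\|F_\eta-A_RF_\eta\|\le2\int_{\bT\setminus B_{R-R_0}}|\eta|$. The function $F-F_\eta$ has no component with $|k|<1/K$. By Proposition \ref{high},
\be\label{s1}
\|S(t)(F-F_\eta)\|=O(t^{-\infty}).
\ee

{\bf 2. Replacement by the density field.} Let $\Gamma=F_\eta-\f{m(F)}\chi Y(\eta)$, which is localized by (\ref{phi}). The two examples following Proposition \ref{BG} show that $\Pi\Gamma$ is a superposition with $\sA\le C\beta_0$. By (\ref{BG1}) and (\ref{YY}), the covariances with $Y(\psi)$ of its two terms are both equal to $m(F)\int\eta\psi\,dx$, up to $C\beta_0\|\na\psi\|_{L^2}$. So $\sB\le C\beta_0$.

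Given the positions, the functions $\tau_w(F-\Pi F)$ and $\tau_{w'}(F-\Pi F)$ are centered, and they are independent if $|w-w'|_\infty>2R_0$. Hence $\|\Gamma-\Pi\Gamma\|\le C\beta_0$. Proposition \ref{low} gives
\be\label{s2}
\Big\|S(t)F_\eta-\f{m(F)}\chi S(t)Y(\eta)\Big\|\lesssim c_L\,\beta_0\,t^{-\f12}.
\ee

{\bf 3. Evolution of the density field.} Define the current $J(\phi)=\sum_jv_j\cdot\na\phi(x_j)$. Then
\[
\w{J(\phi),J(\psi)}=\rho\int\na\phi\cdot\na\psi\,dx,\qquad PY(\phi)=TY(\phi)=J(\phi),\qquad PJ(\phi)=J(\phi)+TJ(\phi).
\]
Since $\na V$ is odd,
\[
TJ(\phi_s)=\sum_jv_j\cdot\phi_s''(x_j)v_j-\sum_{i\ne j}\mathcal K_s(x_i,x_j),
\]
where $\mathcal K_s(x,y)=\f12\na V(x-y)\cdot\big(\na\phi_s(x)-\na\phi_s(y)\big)$. By (\ref{phi}), for every $M$,
\be\label{K}
|\mathcal K_s(x,y)|\le C_MK^{-n-2}\,\w{x/\sqrt t}^{-M}\w{x-y}^{-M}.
\ee
The corrected field $U_s=Y(\phi_s)-J(\phi_s)$ satisfies
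\be\label{duh}
(\partial_s+P)U_s=\Gamma^s,\qquad\Gamma^s=D\,Y(\Delta\phi_s)-TJ(\phi_s)-D\,J(\Delta\phi_s).
\ee

We check that Proposition \ref{low} applies to $\Gamma^s$ with $\beta=C\beta_2$. Clearly $\bE\Gamma^s=0$. By (\ref{phi}), (\ref{K}) and the Poisson bounds on moments, $\|\Gamma^s\|_p\le Ct^C$. For the same reasons, when $R\ge t^{\f12+\delta'}$, the sum of the terms involving a particle outside $B_R$ is $O(R^{-\infty})$ in $L^2$. So $\Gamma^s$ is localized. The independence of the velocities gives $\|\Gamma^s-\Pi\Gamma^s\|\le C\beta_2$. Next,
\[
\Pi\Gamma^s=(D-1)\,Y(\Delta\phi_s)+\sum_{i\ne j}\mathcal K_s(x_i,x_j).
\]
The last sum is the superposition of the functions $\Gamma_w=\sum_{i\ne j}\one_{B_{1/2}}(x_i-w)\,\mathcal K_s(x_i,x_j)$, and (\ref{K}) gives
\[
|a_x\Gamma_w|\le C_MK^{-n-2}\,\w{w/\sqrt t}^{-M}\w{x-w}^{-M}\,\nu(w).
\]
Hence $\sA\le C\beta_2$. Finally, $T$ is antisymmetric, so
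\[
\w{TJ(\phi_s),Y(\psi)}=-\w{J(\phi_s),J(\psi)}=\rho\int\psi\,\Delta\phi_s\,dx .
\]
It is here that the value $D=\rho/\chi$ is used. It gives
\[
\Cov(\Pi\Gamma^s,Y(\psi))=D\Big(\w{Y(\Delta\phi_s),Y(\psi)}-\chi\int\psi\,\Delta\phi_s\,dx\Big),
\]
and $\sB\le C\beta_2$ by (\ref{YY}).

Duhamel's formula for (\ref{duh}) and Proposition \ref{low} now yield
\[
\|U_t-S(t)U_0\|\le\int_0^t\|S(t-s)\Gamma^s\|\,ds\lesssim c_L\,\beta_2\,t^{\f12}.
\]
Moreover $\|J(\phi_s)\|\le C\beta_1$, and $\|\phi_t-p_t\|_{L^2}=O(t^{-\infty})$ because $t/K^2$ is a positive power of $t$. With Lemma \ref{lin} we obtain
\be\label{s3}
\|S(t)Y(\eta)-Y(p_t)\|\lesssim c_L\,\beta_2\,t^{\f12}+\beta_1 .
\ee

By (\ref{s1}), (\ref{s2}) and (\ref{s3}), the left-hand side of (\ref{maina}) is at most $Cc_L\,t^{-\f n4-\f12+O(\delta)}$. Since $c_L\le Ct^{\f12-\kappa+\delta}$ in every dimension, (\ref{maina}) follows by taking $\delta$ small. \ef

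\noindent{\bf Proof of Theorem \ref{main} (b).} For $t\le\Lambda$ one has $\|p_t\|_{L^2}\le Ct^{-\f n4}$ and $\|\na p_t\|_{L^2}\le Ct^{-\f n4-\f12}$. Also, $p_t(x)$ differs from $(4\pi Dt)^{-\f n2}e^{-|x|^2/4Dt}$ by $O(t^{-\infty})$, uniformly in $x$. By (\ref{YY}),
\be\label{last}
\w{Y(p_t),\tau_xY(p_t)}=\chi\,p_{2t}(x)+O(t^{-\f n2-\f12}).
\ee
Taking $x=0$ and using (\ref{maina}) and Lemma \ref{lin}, we get (\ref{mainv}).

The reversal of velocities leaves $m(G)$ and $Y(p_t)$ unchanged, so (\ref{maina}) also holds for $S(t)^*G$. We write
\[
\Cov\big(S(t)F,\tau_xG\big)=\Cov\big(S(t/2)F,\ \tau_xS(t/2)^*G\big)
\]
and apply (\ref{maina}) to both factors. Together with (\ref{last}) at time $t/2$, this proves (\ref{mainb}). \ef

\begin{thebibliography}{99}

\bibitem{bcdp} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, J. Funct. Anal. 232 (2006), 222--258.

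\bibitem{bl} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{ccr} N. Cancrini, F. Cesi, C. Roberto, Diffusive long-time behavior of Kawasaki dynamics, Electron. J. Probab. 10 (2005), 216--249.

\bibitem{gj} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller, Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps, arXiv:2606.28009.

\bibitem{gu} C. Gu, Decay of semigroup for an infinite interacting particle system on continuum configuration spaces, arXiv:2007.04058.

\bibitem{gy} C. Gu, L. Yang, Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes, arXiv:2509.20797.

\bibitem{hs} B. Helffer, J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994), 349--409.

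\bibitem{h} F. H\'erau, Short and long time behavior of the Fokker-Planck equation in a confining potential and applications, J. Funct. Anal. 244 (2007), 95--118.

\bibitem{jlqy} E. Janvresse, C. Landim, J. Quastel, H.-T. Yau, Relaxation to equilibrium of conservative dynamics I: zero-range processes, Ann. Probab. 27 (1999), 325--360.

\bibitem{kko} Yu. Kondratiev, T. Kuna, N. Ohlerich, Spectral gap for Glauber type dynamics for a special class of potentials, Electron. J. Probab. 18 (2013).

\bibitem{kl} Yu. Kondratiev, E. Lytvynov, Glauber dynamics of continuous particle systems, Ann. Inst. H. Poincar\'e Probab. Statist. 41 (2005), 685--702.

\bibitem{nw} R. Novak, X. P. Wang, On the Kramers-Fokker-Planck equation with decreasing potentials in dimension one, arXiv:1712.01660.

\bibitem{ot} S. Olla, C. Tremoulet, Equilibrium fluctuations for interacting Ornstein-Uhlenbeck particles, Comm. Math. Phys. 233 (2003), 463--491.

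\bibitem{ov} S. Olla, S. R. S. Varadhan, Scaling limit for interacting Ornstein-Uhlenbeck processes, Comm. Math. Phys. 135 (1991), 355--378.

\bibitem{pwz} X. Pan, X. P. Wang, L. Zhu, The Kramers-Fokker-Planck equation with a decaying potential in $\bR^n$, $n\ge4$, arXiv:2505.09270.

\bibitem{sp} H. Spohn, Equilibrium fluctuations for interacting Brownian particles, Comm. Math. Phys. 103 (1986), 1--33.

\bibitem{v} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. 202 (2009), no. 950.

\bibitem{w} X. P. Wang, Large-time asymptotics of solutions to the Kramers-Fokker-Planck equation with a short-range potential, Comm. Math. Phys. 336 (2015), 1435--1471.

\bibitem{wl} Witten Laplacian method for Gibbs point processes: exponential decay of correlations, preprint, arXiv:2612.28431.

\end{thebibliography}

\end{document}
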